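\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\E{{\mathbb E}}\def\Pr{{\mathbb P}}
\def\calL{{\mathcal L}}\def\grE{{\mathfrak E}}\def\bfc{{\mathbf c}}\def\bfn{{\mathbf n}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}\def\lA{\lessapprox}
\def\d{{\,{\rm d}}}

\begin{document}
\title{Gaps between values of binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} The gaps between the values up to $X$ of a positive definite binary
quadratic form are $O(X^{1/4})$, by an argument of Bambah and Chowla. We show that the
exponent $1/4$ can be lowered for all forms of determinant $1$ outside a set of Hausdorff
dimension at most $7/9$. The gaps are $O(X^{2/13+\eps})$ for almost every form, and
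$O(X^{7/30+\eps})$ for almost every diagonal form. In each case we obtain the expected
asymptotic formula for the number of values in every interval of this length.
\end{abstract}
\maketitle

\section{Introduction} When $\zeta$ lies in the upper half-plane, write
$Q_\zeta(x,y)=|x+\zeta y|^2/{\rm Im}\,\zeta$. This form has determinant $1$, and each
positive definite binary quadratic form is a multiple of exactly one $Q_\zeta$. For
$\bfc\in\R^2$, put
$$N_\zeta(\bfc;X,H)=\#\{\bfn\in\Z^2:X<Q_\zeta(\bfn-\bfc)\le X+H\}.$$
Bambah and Chowla \cite{BC} observed in 1947 that an interval $(X,X+H]$ contains a sum
of two squares once $H$ exceeds a suitable multiple of $X^{1/4}$. Their proof chooses the
two variables greedily, and on completing the square it applies to any positive definite
form. The problem of improving this bound, which is attributed to Littlewood, appears in the
lists of Montgomery \cite{Mon} and Green \cite{Gre}. So far as we know, a smaller exponent
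has not been obtained for any form, nor for almost all forms. Our purpose is to solve the
metric version of this problem, both for general forms and for diagonal ones.

The annulus in question has area $\pi H$, so that one expects the formula
\begin{equation}\label{1.1}
N_\zeta(\bfc;X,H)=(\pi+o(1))H\quad (X\to\infty).
\end{equation}
For $0<\theta<1$, let $\grE(\theta)$ be the set of $\zeta$ for which (\ref{1.1}) fails to hold
uniformly for $\bfc\in\R^2$ and $X^\theta\le H\le X$.

\begin{theorem}\label{t1.1} When $0<\theta\le 10/33$, the Hausdorff dimension of
$\grE(\theta)$ is at most
$$\Delta(\theta)=\frac{\max\{4-15\theta,\ \tfrac{10}{3}-11\theta\}}{1-\theta}.$$
When $\theta>10/33$, the set $\grE(\theta)$ is empty.
\end{theorem}

Since $\Delta(\theta)<2$ for $\theta>2/13$, and $\Delta(1/4)=7/9$, we have the following
consequence.

\begin{corollary}\label{c1.2} For almost every $\zeta$ and each $\eps>0$, the gaps between
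consecutive values of $Q_\zeta$ on $\Z^2$ up to $X$ are $O(X^{2/13+\eps})$. For every
$\zeta$ outside a set of Hausdorff dimension at most $7/9$, there is a number $\delta>0$
for which these gaps are $O(X^{1/4-\delta})$.
\end{corollary}

The diagonal forms correspond to the imaginary axis, and $\Delta(\theta)<1$ for
$\theta>7/30$.

\begin{corollary}\label{c1.3} For almost every $\alpha>0$ and each $\eps>0$, one has
$$\#\{(m,n)\in\Z^2:X<\alpha m^2+n^2\le X+H\}\sim\pi\alpha^{-1/2}H,$$
uniformly for $X^{7/30+\eps}\le H\le X$.
\end{corollary}

The values of $Q_\zeta$ make up the spectrum of a flat torus, and the numbers
$\alpha m^2+n^2$ with $m,n\ge 1$ that of a rectangular billiard. Generic spectra of this
kind are expected to have Poisson statistics, and hence gaps of size $O(X^\eps)$. Sarnak
\cite{Sar} determined the pair correlation for almost all tori. Blomer, Bourgain,
Radziwi\l\l\ and Rudnick \cite{BBRR} studied the smallest gap for rectangles, and drew
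attention to the largest. A lower bound for the largest gap of a generic torus is due to
Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR}. Germain and Rydin Myerson \cite{GRM}
conjecture, as the $L^\infty$ case of a bound for spectral projectors, that
$N_\zeta({\mathbf 0};X,H)\ll H$ for $H\ge X^\eps$ when the form is generic, or generic
diagonal. Theorem \ref{t1.1} confirms this for $H\ge X^{2/13+\eps}$ and
$H\ge X^{7/30+\eps}$, respectively.

The usual route to (\ref{1.1}) is to difference the formula in the circle problem. For sums of
two squares, Huxley \cite{Hux03} obtained the error exponent $131/416$. This has been
reduced by Li and Yang \cite{LY}, by Cen, Gao, Zhang and Zhang \cite{CGZZ}, and most
recently by Wang \cite{Wan}, who reaches $293/940=0.3117\ldots$. Since the error term is
$\Omega(X^{1/4})$, no estimate of this type can pass the exponent of Bambah and Chowla.
Our method does not pass it for any specified form, so that Littlewood's problem for
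$x^2+y^2$ remains open. The last assertion of Theorem \ref{t1.1} does, however, reach
shorter intervals than the estimates just cited, for $10/33=0.3030\ldots$.

\begin{corollary}\label{c1.4} Let $r(n)$ be the number of representations of $n$ as a sum of
two squares. Then $\sum_{X<n\le X+H}r(n)\sim\pi H$, uniformly for
$X^{10/33+\eps}\le H\le X$.
\end{corollary}

For the related problem of integer points near a general fixed curve, see \cite{Hux96} and
the recent preprint \cite{Near}. We make no comparison between Corollary \ref{c1.4} and
the latter work.

All of our conclusions come from a single estimate for large deviations.

\begin{theorem}\label{t1.5} Let $\Omega$ be a compact subset of the upper half-plane, and
let $\vartheta>0$. When $1\le H\le X^{1/3}$, the set of
$(\zeta,\bfc,Y/X)\in\Omega\times[0,1)^2\times[1,2]$ for which
$$|N_\zeta(\bfc;Y,H)-\pi H|>\vartheta H$$
has measure $O_{\Omega,\vartheta,\eps}\bigl(X^\eps(H^{-10}+H^{-6}X^{-2/3})\bigr)$.
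\end{theorem}

A computation of the variance would give $O(H^{-1})$ here. The source of the exponent $10$
is that ellipses depend on five parameters, whose variation displaces a short arc by an
arbitrary quartic polynomial. The decoupling theorem of Bourgain, Demeter and Guth
\cite{BDG} then controls a twentieth moment. For this reason it pays to vary the centre, even
if one cares only for $\bfc={\mathbf 0}$. On very short arcs the quartic term is no longer
available, but area-preserving affine maps still supply every cubic polynomial. We use them to
show that short arcs seldom contain many more points than they should.

Several devices are borrowed. The weighted moment in \S3 is a form of the refined decoupling
of Guth, Iosevich, Ou and Wang \cite{GIOW} (see \cite{CLPY} for curves). The separation of
an incidence count into high and low frequencies follows Guth, Solomon and Wang
\cite{GSW}, and was combined with decoupling for the moment curve by Gan, Guo and Wang
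\cite{GGW}. Collinear points are removed in \S2 in the manner of Huxley \cite{Hux96}. In
\S4 we use Wolff's two-ends reduction \cite{Wol}, and count quadruples of points, as did
Swinnerton-Dyer \cite{SD}. In \S5 we use local constancy and a Borel--Cantelli argument to
make a metric estimate uniform in some of the parameters, as Wooley \cite{Woo} does for
Weyl sums.

In \S\S2--5 we fix a sufficiently small $\eta>0$, and take $T$ sufficiently large in terms of
all fixed quantities. We let $K$ be the power of $2$ with $T^\eta\le K<2T^\eta$, and put
$$A=K^6\quad\text{and}\quad B=A^4.$$
Implicit constants may depend on $\eta$, $\eps$, $\Omega$, $\vartheta$, on constants implicit
in hypotheses, and on bounds for the Schwartz seminorms of test functions. The letters
$C,C_0,C_1,\ldots$ denote {\it absolute} constants, and $U\lA V$ means that $U\ll K^CV$ for
some such $C$. The {\it spectrum} of a function is the support of its Fourier transform.

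\section{Lattice points near an elliptic arc} By a {\it grid} we mean a translate $\calL$ of a
lattice of covolume $1$ in $\R^2$, and by its {\it vectors} the non-zero elements of
$\calL-\calL$. The space of grids carries a probability measure invariant under affine maps of
determinant $1$. For this measure, the expected number of points in a set is equal to its area.
Throughout \S\S2--4 our parameters satisfy
\begin{equation}\label{2.1}
\tfrac12T^{-2}\le\kappa\le 4T^{-2},\quad T^{-3/2}\le h\le K,\quad 1\le\ell\le TK^{-2}.
\end{equation}

Put $q(x,y)=x^2+\kappa y^2-2y$. The ellipse $q=0$ is parametrised by
$$\gamma(t)=\bigl(\kappa^{-1/2}\sin(\kappa^{1/2}t),\ \kappa^{-1}(1-\cos(\kappa^{1/2}t))\bigr),$$
and one has $\det(\gamma',\gamma'')=1$ and $\gamma'''=-\kappa\gamma'$. Each point other
than the centre is of the shape $z=\gamma(t)+s\gamma''(t)$ with $s<1/\kappa$, and then
$q(z)=-2s+\kappa s^2$. The coordinate $t=t(z)$ is defined modulo $2\pi\kappa^{-1/2}$, and
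differences of such coordinates are taken with least absolute value. The affine map sending
$\gamma(t)$ to $\gamma(t+t_0)$ has determinant $1$ and preserves $q$. We call it a
{\it rotation}.

Write a vector $v$ as $v_1(t)\gamma'(t)+v_2(t)\gamma''(t)$. Then $v_1'=\kappa v_2$ and
$v_2'=-v_1$, so that $\alpha(v)=(v_1^2+\kappa v_2^2)^{1/2}$ is independent of $t$. Direct
calculation gives
\begin{equation}\label{2.2}
q(z+jv)=q(z)-2j(1-\kappa s)v_2(t)+j^2\alpha(v)^2
\end{equation}
and
\begin{equation}\label{2.3}
\det(z,v)=\det(\gamma(t),v)-sv_1(t),\qquad \frac{\rm d}{{\rm d}t}\det(\gamma(t),v)=v_2(t).
\end{equation}
We define
$$\|v\|_{h,t}=\max\{h^{-1/2}|v_1(t)|,\ h^{-1}|v_2(t)|\},$$
and let $\lambda_h(z)$ be the least value of $\|v\|_{h,t(z)}$ among the vectors of $\calL$.
Thus $\lambda_h$ decreases with $h$, and $\lambda_{2h}\ge\tfrac12\lambda_h$. It is
unchanged when $z$ and $\calL$ are rotated together.

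By Pick's theorem, the points of a grid in a convex set of area $a$ are either collinear or at
most $2a+2$ in number. In particular, a symmetric convex set of area $a$ contains $O(1+a)$
primitive vectors. We also need the bound
\begin{equation}\label{2.4}
\#\{j\in\Z:q(z+jv)\ll Ah\}\ll 1+A\|v\|_{h,t(z)}^{-1},
\end{equation}
valid whenever $q(z)\ll Ah$. To see this, take $E\asymp Ah$ with $|q(z)|<E$. The real
solutions $j$ of $|q(z+jv)|\le E$ form one interval, or two of equal length. Call this length
$d$. On the interval containing $0$, the quadratic polynomial (\ref{2.2}) has first derivative
$O(E/d)$ and second derivative $O(E/d^2)$. Hence $\|v\|_{h,t(z)}\ll A/d$, which gives
(\ref{2.4}).

\begin{lemma}\label{l2.1} Let $I$ be an interval of length $O(\ell)$. Then every grid has
$O(AB\ell)$ points $z$ with
\begin{equation}\label{2.5}
t(z)\in I,\quad q(z)\ll Ah\quad\text{and}\quad\lambda_h(z)\gg 1/B.
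\end{equation}
\end{lemma}

\begin{proof} After subdividing and rotating, it suffices to treat $I=[0,1]$. The points then
lie in a rectangle of area $O(A^2)$. If they are not collinear there are $O(A^2)$ of them, and
if they are, then (\ref{2.4}) shows that there are $O(AB)$.
\end{proof}

The points at which $\lambda_h$ is small are controlled by the next lemma.

\begin{lemma}\label{l2.2} {\rm (i)} Suppose that $h\le h_1\le K$. In every grid, the number
of points satisfying {\rm (\ref{2.5})} and $\lambda_{h_1}(z)<2/B$ is $\lA 1+h_1\ell$.

{\rm (ii)} Suppose that $\alpha(v)\gg T^{-1/2}$ for all vectors $v$ of $\calL$. Then the
number of $z\in\calL$ with $|q(z)|\le Ah$ and $\lambda_h(z)<2/B$ is $O(hT/A)$.
\end{lemma}

\begin{proof} For $0<\lambda\le 1$, let $R(h,\lambda)$ count the points with $t(z)\in I$,
$q(z)\ll Ah$ and $\lambda/2\le\lambda_h(z)<\lambda$, where for the moment $I$ may also be a
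full period. Attach to each such point a primitive vector $v$ attaining $\lambda_h(z)$. The set
$J_v=\{t\in I:\|v\|_{h,t}<\lambda\}$ consists of $O(1)$ intervals. The numbers $\det(z,v)$ lie
in a coset of $\Z$, so by (\ref{2.3}) the points attached to $v$ lie on
$O(A^2+\lambda h|J_v|)$ lines parallel to $v$. It follows from (\ref{2.4}) that
\begin{equation}\label{2.6}
R(h,\lambda)\ll A\lambda^{-1}\sum_v(A^2+\lambda h|J_v|),
\end{equation}
the sum being over primitive $v$ with $J_v$ non-empty. All of these have
$\alpha(v)\ll\lambda h^{1/2}$.

When $|I|\ll\ell$, fix $t_0\in I$. The vectors in (\ref{2.6}) satisfy $v_1(t_0)\ll h^{1/2}$ and
$v_2(t_0)\ll h+h^{1/2}\ell$, so their number is $\lA 1+h\ell$. Each $t$ belongs to
$O(1+h^{3/2})$ sets $J_v$, whence $\sum|J_v|\lA\ell$. Thus $R(h,\lambda)\lA 1+h\ell$ for
$\lambda\asymp 1/B$. Given a point as in (i), let $h'$ be the least of the numbers
$2^{-j}h_1\ge h$ for which $\lambda_{h'}(z)<2/B$. Then $\lambda_{h'}(z)\asymp 1/B$, and (i)
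follows on summing the last estimate over the $O(\log T)$ choices of $h'$.

In case (ii), the number of vectors with $\alpha(v)\le a$ is $O(a^2T)$ for every $a>0$. The
function $v_2$ is a sinusoid with amplitude $\kappa^{-1/2}\alpha(v)$ and period
$2\pi\kappa^{-1/2}$, so that $|J_v|\ll\lambda h/\alpha(v)$. Hence (\ref{2.6}) has
$O(\lambda^2hT)$ terms, and $\sum|J_v|\ll\lambda^2h^{3/2}T$. We find that
$R(h,\lambda)\ll A^3\lambda hT$, and it remains to sum over dyadic $\lambda\le 2/B$.
\end{proof}

\section{A weighted mean value estimate} Call a Schwartz function $\psi$ {\it admissible} if
its spectrum lies in $\{\xi:\tfrac12\le|\xi|\le 2\}$. By means of a smooth partition of
unity, it may be written as a sum of $O(K^4)$ {\it narrow} functions. These have spectrum in
a subinterval of that set of length $K^{-4}$, and satisfy
$$|\psi(s)|+|\psi'(s)|\ll_D(1+K^{-4}|s|)^{-D}\quad(D>0).$$

Put $\chi(t)=\max\{0,1-|t|\}$ and $\varphi(y)=\min\{1,\max\{0,y-1\}\}$. Define $a_h(z)$ to be
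$\varphi(B\lambda_h(z))$ when $|q(z)|\le Ah$, and $0$ otherwise. For $\psi$ admissible or
narrow, and $i\in\Z$, we write
$$F_i(\ell,h)=\sum_{z\in\calL}\psi(q(z)/h)\,a_h(z)\,\chi\bigl((t(z)-i\ell)/\ell\bigr).$$
Let $b(\ell)=16\cdot 4^{\log\ell/\log K}$, so that $b(\ell)\ll 1$ and $b(\ell/K)=b(\ell)/4$. We
denote by $M_i(\ell,h)$ the number of $z\in\calL$ with
\begin{equation}\label{3.1}
|t(z)-i\ell|\le b\ell,\quad|q(z)|\le bAh\quad\text{and}\quad\lambda_h(z)\ge(bB)^{-1},
\end{equation}
where $b=b(\ell)$. The element of area is $\tfrac12\d t\d q$, and so, by Lemma \ref{l2.1},
\begin{equation}\label{3.2}
F_i\ll M_i\ll AB\ell\quad\text{and}\quad\E M_i\ll Ah\ell.
\end{equation}
For $r\in\{7,11\}$ we define $Z_{r,i}(\ell,h)\ge 0$ by
$$Z_{r,i}^r=|F_i|^{2r-2}M_i^{2-r},$$
with the value $0$ when $M_i=0$. Then $Z_{r,i}\ll M_i$. On considering whether or not
$|F_i|>\delta M_i$, one sees also that
\begin{equation}\label{3.3}
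|F_i|\le\delta M_i+\delta^{-1}Z_{r,i}\quad(0<\delta\le 1).
\end{equation}
By rotation, the distributions of these quantities do not depend on $i$. We omit the suffix
$i$ when it is $0$.

We next describe our perturbations, which depend on $\ell$ and $h$. Put
$$x=\ell\xi,\quad y=\ell^2\upsilon,\quad k=\kappa\ell^2\quad\text{and}\quad\rho=h\ell^{-2}.$$
For $u=(u_0,\ldots,u_4)\in\R^5$, let $g_u$ be the time-one map of the flow
$$\dot\xi=\rho(u_2\xi+u_3\upsilon),\qquad\dot\upsilon=\rho(u_0+u_1\xi-u_2\upsilon).$$
This is an affine map of determinant $1$, with inverse $g_{-u}$. Put also
$\kappa_u=\kappa+u_4h\ell^{-4}$. A superscript $u$ will indicate that $z$, $\calL$ and $\kappa$
have been replaced by $g_uz$, $g_u\calL$ and $\kappa_u$.

\begin{lemma}\label{l3.1} Suppose that $\ell\ge K^{12}$ and $|u|\le K^5$, and that $\kappa_u$
satisfies {\rm (\ref{2.1})}. Let $z$ be a point with $\tau=t(z)/\ell\ll 1$ and $q(z)\ll Ah$.
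Then
$$t^u=t+O(K^6/\ell),\qquad\lambda_h^u=\bigl(1+O(K^6/\ell)\bigr)\lambda_h,$$
and
$$q^u/h=q/h+u\cdot V(z)+O(1/\ell),$$
where $V(z)$ is independent of $u$, and
$$V(z)=(-2,\,-2\tau,\,3\tau^2,\,\tau^3,\,\tfrac14\tau^4)+O(K^{-4}).$$
Moreover, the gradient of $q^u/h$ with respect to $u$ is $V(z)+O(1/\ell)$.
\end{lemma}

\begin{proof} We have $q/h=\rho^{-1}(\xi^2+k\upsilon^2-2\upsilon)$, and the perturbation
replaces $k$ by $k+\rho u_4$. Taylor's theorem gives the expansion of $q^u/h$, with
$$V(z)=\bigl(2k\upsilon-2,\ (2k\upsilon-2)\xi,\ 2\xi^2+2\upsilon-2k\upsilon^2,\
2\xi\upsilon,\ \upsilon^2\bigr).$$
The remainder is $O(\rho|u|^2)$ and its gradient is $O(\rho|u|)$, and both are $O(1/\ell)$.
The approximation to $V(z)$ follows because $\xi-\tau$ and $\upsilon-\tfrac12\tau^2$ are
$O(k+A\rho)=O(K^{-4})$.

Next, the function $\tau=k^{-1/2}\arctan(k^{1/2}\xi/(1-k\upsilon))$ is smooth for bounded
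$\xi,\upsilon$ and small $k$, including $k=0$. It therefore changes by $O(\rho|u|)$, which
gives the estimate for $t^u$. In the coordinates $(\xi,\upsilon)$, the frame
$(\ell\gamma',\ell^2\gamma'')$ is a smooth function of $(\tau,k)$ with determinant $1$. Hence,
for every vector $v$, the pair $(v_1/\ell,v_2/\ell^2)$ is multiplied by a matrix within
$O(\rho|u|)$ of the identity. The relative change in $\|v\|_{h,t}$ is consequently
$$\ll\rho|u|(1+\ell h^{-1/2}+h^{1/2}\ell^{-1})\ll K^6/\ell,$$
and the same is then true of $\lambda_h$.
\end{proof}

The decoupling theorem \cite{BDG} will be used in the following form, for which see
\cite[Theorem 1.2 and \S3.3]{GLYZ}. Let $n\in\{3,4\}$, $p=n(n+1)$ and
$\Gamma(\tau)=(c_1\tau,\ldots,c_n\tau^n)$, with $|c_j|\asymp 1$. Suppose that for $|i|<K$
the function $G_i\in L^p(\R^n)$ has spectrum within $O(K^{-n})$ of
$\Gamma([(i-1)/K,(i+1)/K])$. Then
\begin{equation}\label{3.4}
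\Bigl\|\sum_iG_i\Bigr\|_p^p\ll K^\eta\Bigl(\sum_i\|G_i\|_p^2\Bigr)^{p/2}.
\end{equation}

We identify $\R^n$ with the set of $u$ having only $u_1,\ldots,u_n$ non-zero. Fix a non-zero
Schwartz function $\varpi$ on $\R^n$ with spectrum in the unit ball, and let $\mu$ be the
probability measure with density proportional to $|\varpi(K^{-4}u)|^p$. Its restriction $\nu$
to the ball $|u|\le K^5$ has mass $1+O(T^{-100})$. Finally, regarding $h$ and $\psi$ as fixed,
write $\Phi_r(\ell,\kappa)$ for the mean of $Z_r(\ell,h)^r$ over all grids.

\begin{lemma}\label{l3.2} Let $(n,r)$ be $(3,7)$ or $(4,11)$, and let $\psi$ be narrow.
Suppose that $\ell\ge K^{12}$, and that $\kappa_u$ satisfies {\rm (\ref{2.1})} for all
$u\in\R^n$ with $|u|\le K^5$. Then
$$\int\Phi_r(\ell,\kappa_u)\d\nu(u)\ll K^{1+\eta}\int\Phi_r(\ell/K,\kappa_u)\d\nu(u)+K^Ch\ell.$$
\end{lemma}

\begin{proof} Note that $p=2r-2$. In this proof $F$, $M$ and $Z$ refer to the length $\ell$,
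whilst $F_i$, $M_i$ and $Z_i$ refer to $\ell/K$. Since $\chi$ is piecewise linear, we have
$$F=\sum_{|i|<K}(1-|i|/K)F_i.$$
Fix a grid $\calL$. Let $N_i$ be the number of its points satisfying (\ref{3.1}) with $\ell/K$
in place of $\ell$ and with $b=b(\ell)/2$, and put $N=\sum N_i$. Each point is counted $O(1)$
times in $N$. As $b(\ell/K)=b(\ell)/4$, Lemma \ref{l3.1}, applied to the perturbation and to
its inverse, shows that
\begin{equation}\label{3.5}
M_i^u\le N_i\quad\text{and}\quad N\ll M^u\qquad(|u|\le K^5).
\end{equation}

Now put
$$f_i(u)=\sum_{z\in\calL}\psi\bigl(q(z)/h+u\cdot V(z)\bigr)a_h(z)\chi(Kt(z)/\ell-i).$$
When $|u|\le K^5$, only points counted by $N_i$ contribute to $f_i(u)$ or to $F_i^u$. By
Lemma \ref{l3.1}, the two contributions of any one point differ by $O(K^6/\ell)$. The sharp
cut-off in $a_h$ causes no difficulty here, since $\psi(s)\ll T^{-100}$ for $|s|\ge A/2$. Lemma
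\ref{l2.1} gives $N_i\lA\ell$, and thus
\begin{equation}\label{3.6}
|F_i^u-f_i(u)|\lA 1.
\end{equation}
Both terms vanish when $N_i=0$, and we discard such indices.

Let $\xi_0$ lie in the spectrum of $\psi$, and let $\Gamma(\tau)$ consist of the first $n$
coordinates of $\xi_0(-2\tau,3\tau^2,\tau^3,\tfrac14\tau^4)$. Then $f_i(u)\varpi(K^{-4}u)$ has
spectrum within $O(K^{-4})$ of $\Gamma([(i-1)/K,(i+1)/K])$. By (\ref{3.4}) and H\"older's
inequality, we obtain
$$\int\Bigl|\sum_i(1-|i|/K)f_i\Bigr|^p\d\mu\ll K^\eta N^{p/2-1}\sum_iN_i^{1-p/2}\int|f_i|^p\d\mu.$$
Since $f_i\ll N_i\ll T^2$, the region $|u|>K^5$ contributes $O(1)$ to each integral on the right.
We divide by $N^{p/2-1}$, and use (\ref{3.5}) and (\ref{3.6}), to conclude that
$$\int(Z^u)^r\d\nu\ll K^\eta\sum_i\int(Z_i^u)^r\d\nu+K^CN.$$
This holds also when $N=0$. The lemma follows on averaging over $\calL$, because each $g_u$
preserves the measure, and $\E N\ll Ah\ell$.
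\end{proof}

\begin{lemma}\label{l3.3} For each $\kappa$, and each admissible or narrow $\psi$, one has
$\Phi_7(\ell,\kappa)\lA h\ell$.
\end{lemma}

\begin{proof} By H\"older's inequality we may suppose $\psi$ to be narrow. When
$\ell<K^{12}$, the estimates (\ref{3.2}) give $Z_7^7\ll M^7\lA M$, and the conclusion follows.
Otherwise we apply Lemma \ref{l3.2} with $n=3$, in which case $\kappa_u=\kappa$, and obtain
$$\frac{\Phi_7(\ell,\kappa)}{h\ell}\ll K^\eta\,\frac{\Phi_7(\ell/K,\kappa)}{h\ell/K}+K^C.$$
At most $1/\eta$ iterations reduce $\ell$ below $K^{12}$, and together they lose only a factor
$O(K)$.
\end{proof}

\section{Arcs containing many points} Before we can iterate Lemma \ref{l3.2} with $n=4$, we
must show that large values of $M$ are rare. Fix a smooth even function $\Psi$ which is $1$ on
$[-1,1]$ and is supported in $[-2,2]$. Given a Schwartz function $w$ with spectrum in $[-1,1]$,
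define $w_j$ and $\psi_j$ for $j\ge 0$ by
\begin{equation}\label{4.1}
\widehat w_j(\xi)=\widehat w(2^{-j}\xi)\Psi(\xi)\quad\text{and}\quad
\psi_j(s)=w_j(s)-\tfrac12w_{j+1}(s/2).
\end{equation}
Then $w_0=w$ and $\int w_j=\int w$. The functions $\psi_j$ are admissible, and the Schwartz
seminorms of $w_j$ and $\psi_j$ are bounded independently of $j$.

In the next lemma $\kappa$ may be fixed, or random and independent of $\calL$.

\begin{lemma}\label{l4.1} Let $r\in\{7,11\}$. Suppose that $\|Z_r(\ell,h')\|_r\lA Uh'/h$
whenever $h\le h'\le K$ and $\psi$ is admissible. Then there is a random variable $M'\ge 0$
with
$$M(\ell,h)\le K^{C_0}(1+h\ell)+M'\quad\text{and}\quad\|M'\|_r\lA U.$$
\end{lemma}

\begin{proof} Choose $w\ge 0$ as above, with $w\ge 1$ on $[-1,1]$. Let $\mathcal H$ be the set
of numbers $2^jh\le K$ with $j\ge 0$. For $h'\in\mathcal H$, let $F_i^*(h')$ and $Z_i^*(h')$ be
the largest values of $|F_i(\ell,h')|$ and $Z_{r,i}(\ell,h')$ as $\psi$ runs over the functions
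$\psi_j$ with $j\le\#\mathcal H$.

Take $h_0\in\mathcal H$, write $h_j=2^jh_0$, and put
$$S_{i,j}=\sum_{z\in\calL}w_j(q/h_j)a_{h_j}\chi((t-i\ell)/\ell).$$
When $h_{j+1}\le K$, it follows from (\ref{4.1}) that
$$|S_{i,j}-\tfrac12S_{i,j+1}|\le F_i^*(h_j)+
\sum_{z\in\calL}|w_{j+1}(q/h_{j+1})|\,|a_{h_j}-a_{h_{j+1}}|\,\chi((t-i\ell)/\ell).$$
Points with $|q|>Ah_j$ contribute $O(1)$ to the last sum, by Lemma \ref{l2.1} and the decay of
$w_{j+1}$. Any other point that contributes has $\lambda_{h_j}>1/B$ and
$\lambda_{h_{j+1}}<2/B$. By Lemma \ref{l2.2}(i), the sum is therefore $\lA 1+h_j\ell$. When
$K/2<h_j\le K$, Lemma \ref{l2.1} gives $|S_{i,j}|\lA h_j\ell$. Hence
\begin{equation}\label{4.2}
S_{i,0}\ll K^C(1+h_0\ell)+\sum_{h_j\le K}(h_0/h_j)F_i^*(h_j).
\end{equation}

Given $h'\in\mathcal H$, take $h_0$ to be the least element of $\mathcal H$ with
$h_0\ge b(\ell)Ah'$. By Lemma \ref{l2.2}(i), the number of points counted by $M_i(\ell,h')$ for
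which $a_{h_0}\ne 1$ is $\lA 1+h'\ell$. The number remaining is at most the sum of $S_{i',0}$
over $|i'-i|\le b(\ell)+1$. If there is no such $h_0$, then $M_i(\ell,h')\lA h'\ell$ by
(\ref{3.2}). Now put
$$D=\sup_{i\in\Z}\max_{h'\in\mathcal H}2^{-|i|}(h/h')M_i(\ell,h'),$$
which is finite. On combining these remarks with (\ref{4.2}), and applying (\ref{3.3}) with
$\delta=A^{-2}$, we find that
$$D\ll K^C(1+h\ell)+A^{-1}(\log T)D+A^3\sum_{i\in\Z}\sum_{h'\in\mathcal H}2^{-|i|}(h/h')Z_i^*(h').$$
The second term may be absorbed on the left, and the third has $L^r$ norm $\lA U$. Since
$M(\ell,h)\le D$, the proof is complete.
\end{proof}

By Lemma \ref{l3.3}, we may take $r=7$ and $U=(h\ell)^{1/7}$. Thus, for each $\kappa$, we have
\begin{equation}\label{4.3}
\E\bigl(M^7\,{\mathbf 1}[M\ge 2K^{C_0}(1+h\ell)]\bigr)\lA h\ell.
\end{equation}
We improve this tail estimate by applying it to a thicker arc, and using the fact that four
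well-separated points determine a cubic perturbation.

\begin{lemma}\label{l4.2} Let $W=K^{C_1}$, where $C_1$ is sufficiently large. Then for each
$\kappa$, and each $m\ge W^3(1+h\ell)$, one has
$$\Pr(M(\ell,h)\ge m)\lA(h\ell)^4m^{-10}.$$
\end{lemma}

\begin{proof} Put $m_1=mK^{-2}$, and suppose that $M(\ell,h)\ge m$. Let $n(J)$ be the number
of points counted by $M(\ell,h)$ with $t\in J$. Among the dyadic intervals with
$1\le|J|\le\ell$, choose one that maximises $|J|^{-\eta}n(J)$, and call its length $\ell_1$.
Comparison with the longest intervals shows that $n(J)\gg m\ell^{-\eta}$, whence
$n(J)\ge m_1$. Lemma \ref{l2.1} then gives $\ell_1\ge m_1/W\ge W$. Fix a negative power $c$ of
$2$ with $c^\eta\le 1/40$. By maximality, a dyadic subinterval of $J$ of length $c\ell_1$
accounts for at most $n(J)/40$ of the points.

Put $h_1=m_1/(W\ell_1)$, so that $Wh\le h_1\le 1$. By Lemma \ref{l2.2}(i), the number of our
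points with $t\in J$ and $\lambda_{h_1}<2/B$ is $\lA 1+m_1/W$. This is at most $m_1/2$ when
$C_1$ is large. We choose four of the other points in turn, each choice excluding at most
$3n(J)/40$ points. In this way we see that the following event ${\mathcal A}(J)$ occurs: there
are at least $(m_1/4)^4$ ordered quadruples of points of $\calL$ with
\begin{equation}\label{4.4}
t\in J,\quad|q|\le b(\ell)Ah\quad\text{and}\quad\lambda_{h_1}\ge 2/B,
\end{equation}
whose coordinates $t$ are pairwise at least $c\ell_1$ apart.

In estimating $\Pr({\mathcal A}(J))$ for a fixed interval $J$, we may rotate so that
$J=[0,\ell_1)$. Use the perturbations associated with $\ell_1$ and $h_1$, with $u_4=0$ and
$(u_0,\ldots,u_3)\in[-1,1]^4$. Fix $\calL$, and write $M^*=M(\ell_1,h_1)$. If
$g_u\calL\in{\mathcal A}(J)$, then by Lemma \ref{l3.1} the preimages of the quadruples consist of
points counted by $M^*$, and their coordinates $t$ are at least $c\ell_1/2$ apart. In
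particular $M^*\ge m_1/4$.

Consider any quadruple $z_1,\ldots,z_4$ of points of $\calL$ with these two properties. By
Lemma \ref{l3.1}, the derivative of the map $u\mapsto(q(g_uz_j)/h_1)_{1\le j\le 4}$ is,
throughout the cube, within $O(K^{-4})$ of a fixed matrix. Apart from constant factors in its
columns, this is a Vandermonde matrix with bounded, separated nodes. The map is therefore
bi-Lipschitz, and the set of $u$ for which all four points $g_uz_j$ satisfy (\ref{4.4}) has
measure $O((Ah/h_1)^4)$. On summing over quadruples, we obtain
$$\text{mes}\{u:g_u\calL\in{\mathcal A}(J)\}\ll(Ah/h_1)^4(M^*/m_1)^4\,{\mathbf 1}[M^*\ge m_1/4].$$
Since $h_1\ell_1=m_1/W$, the estimate (\ref{4.3}) applies when $C_1$ is large. Averaging over
$\calL$ therefore yields
$$\Pr({\mathcal A}(J))\lA(h/h_1)^4m_1^{-7}h_1\ell_1\lA(h\ell_1)^4m^{-10}.$$
There are $O(\ell/\ell_1)$ relevant intervals $J$ of each dyadic length $\ell_1\le\ell$, and the
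lemma follows by summation.
\end{proof}

\begin{lemma}\label{l4.3} Let $\kappa$ be uniformly distributed in $[T^{-2},2T^{-2}]$,
independently of $\calL$, and let $\psi$ be admissible. Then
$$\E\,Z_{11}(\ell,h)^{11}\lA h\ell(1+h^4T^2).$$
\end{lemma}

\begin{proof} We may again suppose $\psi$ to be narrow. When $M\le W^3(1+h\ell)$, we use the
bound $Z_{11}^{11}\ll M^4Z_7^7$ and Lemma \ref{l3.3}. For larger $M$, we use
$Z_{11}\ll M\lA\ell$ and Lemma \ref{l4.2} in dyadic ranges. Thus, for each $\kappa$, we have
\begin{equation}\label{4.5}
\Phi_{11}(\ell,\kappa)\lA(1+h\ell)^4h\ell+(h\ell)^4\ell\lA h\ell(1+h^3\ell^4).
\end{equation}
This suffices when $\ell^4<K^6hT^2$. In the contrary case, one has $\ell\ge K^{12}$, and
$|\kappa_u-\kappa|\le K^{-1}T^{-2}$ for $|u|\le K^5$. Let $I$ be a subinterval of
$[\tfrac34T^{-2},3T^{-2}]$, and let $I'$ and $I''$ be its neighbourhoods of radii
$K^{-1}T^{-2}$ and $2K^{-1}T^{-2}$. Integrating the case $n=4$ of Lemma \ref{l3.2} over
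$\kappa\in I'$, we obtain
$$\int_I\frac{\Phi_{11}(\ell,\kappa)}{h\ell}\d\kappa\ll
K^\eta\int_{I''}\frac{\Phi_{11}(\ell/K,\kappa)}{h\ell/K}\d\kappa+K^CT^{-2}.$$
We start from $I=[T^{-2},2T^{-2}]$. After at most $1/\eta$ iterations the length satisfies
$\ell^4<K^6hT^2$, and (\ref{4.5}) completes the proof.
\end{proof}

\section{Values in short intervals} We first prove Theorem \ref{t1.5}. Put $T=(2X)^{1/3}$,
and for $X\le Y\le 2X$ put $\kappa=Y^{-2/3}$, so that $T^{-2}\le\kappa\le 2T^{-2}$. Given
$\zeta\in\Omega$, choose $g\in{\rm SL}_2(\R)$ uniformly from the coset of ${\rm SO}(2)$ on
which $|g\bfn|^2=Q_\zeta(\bfn)$. Let $\calL$ be the image of $g(\Z^2-\bfc)$ under the map
$(x,y)\mapsto(\kappa^{1/4}x,\kappa^{-1/4}y+\kappa^{-1})$. At the point $z$ corresponding to
$\bfn$, one has
\begin{equation}\label{5.1}
q(z)=\kappa^{1/2}(Q_\zeta(\bfn-\bfc)-Y).
\end{equation}
The vectors of $\calL$ satisfy $\alpha(v)^2\gg\kappa^{1/2}$, so Lemma \ref{l2.2}(ii) is
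available. Moreover, the image of Lebesgue measure in $(\zeta,\bfc,Y/X)$ is bounded by a
constant multiple of the distribution of $(\calL,\kappa)$ used in Lemma \ref{l4.3}.
Probabilities below refer to the latter distribution.

\begin{lemma}\label{l5.1} Let $w$ be a Schwartz function with spectrum in $[-1,1]$. Suppose
that $T^{-1}\ll h\le 1$, and put $P=hT$. Then, outside an event of probability
$\lA P^{-10}+P^{-6}T^{-2}$, every pair $(\calL,\kappa)$ arising from the above construction
satisfies
$$\sum_{z\in\calL}w(q(z)/h)=\pi h\kappa^{-1/2}\int w(s)\d s+O(P/K).$$
\end{lemma}

\begin{proof} Put $L=K^{C_0+2}$ and $\ell=T/L$. We may suppose that $P\ge L$, since otherwise
the assertion is trivial. Write $h_j=2^jh$, and choose $J$ with $K/2<h_J\le K$. By (\ref{4.1}),
\begin{equation}\label{5.2}
\sum_zw(q/h)=2^{-J}\sum_zw_J(q/h_J)+\sum_{0\le j<J}2^{-j}\sum_z\psi_j(q/h_j).
\end{equation}
We recall the classical estimate
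$$\#\{\bfn\in\Z^2:Q_\zeta(\bfn-\bfc)\le y\}=\pi y+O((1+y)^{1/3})\quad(y\ge 0),$$
which is uniform in $\bfc$ and in $\zeta\in\Omega$ (see, for example, \cite{Hla}). By
(\ref{5.1}) and partial summation, the first term on the right of (\ref{5.2}) is
$\pi h\kappa^{-1/2}\int w+O(2^{-J}T)$, and here $2^{-J}T\ll P/K$.

In the sum involving $\psi_j$, we insert the weight $a_{h_j}$. By Lemma \ref{l2.2}(ii) and the
decay of $\psi_j$, the cost is $O(h_jT/A)$. The functions $\chi((t-i\ell)/\ell)$, with
$0\le i\le 2\pi\kappa^{-1/2}\ell^{-1}-1$, have sum $1$ outside the arc $|t|\le 2\ell$. Hence,
by (\ref{3.3}), we have
\begin{equation}\label{5.3}
\sum_z\psi_j(q/h_j)\ll h_jT/A+M_0+\sum_{0\le i\le 7L}(L^{-1}M_i+LZ_{11,i}),
\end{equation}
where $M_i$ and $Z_{11,i}$ are evaluated at $(\ell,h_j)$.

Put $U=(P(1+h^4T^2))^{1/11}$. Lemma \ref{l4.3} gives $\|Z_{11}(\ell,h')\|_{11}\lA Uh'/h$ for
$h\le h'\le K$. Since $h\ell\ge 1$, it follows from Lemma \ref{l4.1} that the right hand side of
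(\ref{5.3}) is at most $O(h_jTK^{-2})$ plus a random variable of $L^{11}$ norm $\lA 2^jU$. The
sum over $j$ in (\ref{5.2}) is therefore bounded by $O(P/K)+G$, where $\|G\|_{11}\lA U$.
Markov's inequality shows that
$$\Pr(G>P/K)\lA(U/P)^{11}=P^{-10}+P^{-6}T^{-2},$$
as required.
\end{proof}

For each $R\ge 1$ there are real Schwartz functions $w_R^\pm$, with spectrum in $[-1,1]$,
satisfying
$$w_R^-\le{\mathbf 1}_{(0,R]}\le w_R^+\quad\text{and}\quad\int w_R^\pm(s)\d s=R+O(1),$$
the last constant being absolute. Indeed, let $\Theta\ge 0$ be a Schwartz function of integral
$1$ with such a spectrum. Then ${\mathbf 1}_{(0,R]}*\Theta$ differs from ${\mathbf 1}_{(0,R]}$
by at most $\omega(s)+\omega(s-R)$, where $\omega(s)=\int_{|y|\ge|s|}\Theta(y)\d y$. In turn,
$\omega$ is majorised by a multiple of the convolution of $\Theta$ with the rapidly decreasing
function $\omega(\max\{0,|s|-1\})$.

By (\ref{5.1}), the quantity $N_\zeta(\bfc;Y,H)$ counts the points of $\calL$ with
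$0<q\le H\kappa^{1/2}$. Fix an integer $R$, large in terms of $\vartheta$, and put
$h=H/(RT)$. Then $R'h\le H\kappa^{1/2}<(R'+1)h$ for some integer $R'\in[R,2R]$. We apply Lemma
\ref{l5.1} to the finitely many functions $w_{R'}^-$ and $w_{R'+1}^+$ that can occur. Outside a
set of measure $\lA H^{-10}+H^{-6}X^{-2/3}$, we obtain
$$|N_\zeta(\bfc;Y,H)-\pi H|\le CH/R+O(H/K)\le\vartheta H.$$
Since $K\ll X^\eta$, and the exponent hidden in the symbol $\lA$ is absolute, Theorem
\ref{t1.5} follows on taking $\eta$ small in terms of $\eps$.\vskip.1cm

It remains to deduce Theorem \ref{t1.1}. Fix $\sigma$ with $0<\sigma<\min\{\theta,1/3\}$, a
number $\vartheta\in(0,1)$, and a closed disc $\Omega$ in the upper half-plane. Let $X$ run over
the powers of $3/2$, and put $H=X^\sigma$. Denote by ${\mathfrak B}(X)$ the set of
$\zeta\in\Omega$ for which $|N_\zeta(\bfc;Y,H)-\pi H|>\vartheta H$ for some $\bfc$ and some
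$Y\in[6X/5,9X/5]$. We regard $\bfc$ as a point of $\R^2/\Z^2$.

Take such a triple $(\zeta,\bfc,Y)$, put $\beta=\vartheta/20$, and suppose that
$$|\zeta'-\zeta|\le c_0H/X,\quad|\bfc'-\bfc|\le c_0HX^{-1/2}\quad\text{and}\quad|Y'-Y|\le c_0H.$$
If $c_0>0$ is small enough in terms of $\Omega$ and $\vartheta$, then
$Q_\zeta(\bfn-\bfc)-Y$ and $Q_{\zeta'}(\bfn-\bfc')-Y'$ differ by less than $\beta H$ whenever
either is at most $X$. Thus
$$N_{\zeta'}(\bfc';Y'+\beta H,(1-2\beta)H)\le N_\zeta(\bfc;Y,H)\le
N_{\zeta'}(\bfc';Y'-\beta H,(1+2\beta)H).$$
Consider the exceptional sets of Theorem \ref{t1.5} for the two lengths $(1\pm2\beta)H$, with
$\vartheta/2$ in place of $\vartheta$ and with a slightly larger disc. We have shown that one of
them contains a set of measure
$$\gg(H/X)^3(HX^{-1/2})^2=H^5X^{-4},$$
lying over the disc $|\zeta'-\zeta|\le c_0H/X$. These sets are disjoint for points $\zeta$ at
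least $H/X$ apart. By Theorem \ref{t1.5}, any $(H/X)$-separated subset of ${\mathfrak B}(X)$
therefore has cardinality
\begin{equation}\label{5.4}
\ll X^\eps(X^4H^{-15}+X^{10/3}H^{-11})\ll X^\eps(X/H)^{\Delta(\sigma)}.
\end{equation}

When $\sigma>10/33$ we have $\Delta(\sigma)<0$, and so ${\mathfrak B}(X)$ is empty for large
$X$. Otherwise, the estimate (\ref{5.4}) bounds the number of discs of radius $H/X$ needed to
cover ${\mathfrak B}(X)$. The $d$-th powers of their radii have a finite sum over all $X$
whenever $d>\Delta(\sigma)$. The set of $\zeta$ belonging to infinitely many of the sets
${\mathfrak B}(X)$ thus has Hausdorff dimension at most $\Delta(\sigma)$. The same is true of
the union of these sets over $\vartheta=1/2,1/3,\ldots$, and over countably many discs $\Omega$
covering the upper half-plane.

Suppose that $\zeta$ lies outside this union, that $Y$ is large, and that $Y^\theta\le H'\le Y$.
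Cover $(Y,Y+H']$ by consecutive intervals $(Y_i,Y_i+X_i^\sigma]$, starting from $Y_0=Y$, where
$X_i$ is a power of $3/2$ with $6X_i/5\le Y_i\le 9X_i/5$. The formula (\ref{1.1}) holds for
each of these intervals, uniformly in $i$ and $\bfc$, and the last contributes
$O(Y^\sigma)=o(H')$. Hence $\zeta\notin\grE(\theta)$. For $\theta\le 10/33$ we now let
$\sigma$ tend to $\theta$, and for $\theta>10/33$ we take $\sigma>10/33$. This establishes
Theorem \ref{t1.1}.

The first assertion of Corollary \ref{c1.2} follows on letting $\theta$ decrease to $2/13$ through a
sequence, and the exceptional set in the second is contained in
$\bigcap_{\theta<1/4}\grE(\theta)$. For Corollary \ref{c1.3}, we note that
$\alpha m^2+n^2=\alpha^{1/2}Q_\zeta(n,m)$ with $\zeta=i\alpha^{1/2}$, and that a set of dimension
less than $1$ meets the imaginary axis in a null set. Corollary \ref{c1.4} is the case $\zeta=i$
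and $\bfc={\mathbf 0}$ of the last assertion of Theorem \ref{t1.1}.

\begin{thebibliography}{99}

\bibitem{ABR} C. Aistleitner, V. Blomer and M. Radziwi\l\l, \emph{Triple correlation and long
gaps in the spectrum of flat tori}, J. Eur. Math. Soc. \textbf{26} (2024); arXiv:1809.07881.

\bibitem{BC} R. P. Bambah and S. Chowla, \emph{On numbers which can be expressed as a sum of
two squares}, Proc. Nat. Inst. Sci. India \textbf{13} (1947), 101--103.

\bibitem{BBRR} V. Blomer, J. Bourgain, M. Radziwi\l\l\ and Z. Rudnick, \emph{Small gaps in the
spectrum of the rectangular billiard}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{50} (2017),
1283--1300.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in
Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2)
\textbf{184} (2016), 633--682.

\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of
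refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve},
arXiv:2510.04345.

\bibitem{CGZZ} X. Cen, X. Gao, C. Zhang and J. Zhang, \emph{A new bound for the Gauss circle
problem}, arXiv:2610.21730.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal
sets in $\R^n$}, Camb. J. Math. \textbf{12} (2024).

\bibitem{GRM} P. Germain and S. L. Rydin Myerson, \emph{Bounds for spectral projectors on
generic tori}, arXiv:2207.02967.

\bibitem{Gre} B. Green, \emph{100 open problems}, manuscript.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of
$\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set
problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced
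tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{Hla} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern. I}, Monatsh. Math.
\textbf{54} (1950), 1--36.

\bibitem{Hux96} M. N. Huxley, \emph{Area, lattice points, and exponential sums}, Clarendon
Press, Oxford, 1996.

\bibitem{Hux03} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London
Math. Soc. (3) \textbf{87} (2003), 591--609.

\bibitem{LY} X. Li and X. Yang, \emph{An improvement on Gauss's circle problem and Dirichlet's
divisor problem}, arXiv:2308.14859.

\bibitem{Mon} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number
theory and harmonic analysis}, Amer. Math. Soc., Providence, RI, 1994.

\bibitem{Near} \emph{On the number of integer points near curves}, preprint, arXiv:2612.15288.

\bibitem{Sar} P. Sarnak, \emph{Values at integers of binary quadratic forms}, Harmonic analysis
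and number theory (Montreal, 1996), Amer. Math. Soc., Providence, RI, 1997, 181--203.

\bibitem{SD} H. P. F. Swinnerton-Dyer, \emph{The number of lattice points on a convex curve},
J. Number Theory \textbf{6} (1974), 128--135.

\bibitem{Wan} X. Wang, \emph{Small cap decoupling, exponential sums and lattice points},
arXiv:2611.41762.

\bibitem{Wol} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat.
Iberoamericana \textbf{11} (1995), 651--674.

\bibitem{Woo} T. D. Wooley, \emph{Perturbations of Weyl sums}, Int. Math. Res. Not. IMRN
(2016), no. 9, 2632--2646.

\end{thebibliography}
\end{document}
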